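\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\SLC}{\operatorname{SLC}}
\newcommand{\im}{\operatorname{Im}}

\title{Greedy Parabolic Target-Following Methods\\ for Linear Programming: Degenerate Problems\\ and a Quadratic Bound on the Number of Iterations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Nesterov has shown that two greedy parabolic target-following methods combine the complexity $O(\sqrt n\ln\frac1\epsilon)$ with quadratic and cubic convergence near a non-degenerate solution. We prove that both rates hold for every strictly feasible linear program, and we turn the local statement into a global one. Apart from a term measuring the centrality of the starting point, the same methods need $O(m(n-m)[\ln(n\kappa_*)+\ln\ln\frac1\epsilon])$ predictor steps for relative accuracy $\epsilon$. Here $\kappa_*$ is the scaling-invariant circuit imbalance of the $m\times n$ constraint matrix.

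We then propose a new greedy method without corrector steps. It keeps the bound $O(\sqrt n\ln\frac1\epsilon)$ and, apart from the same term, finds an exact solution in $O(m(n-m)\ln(n\kappa_*))$ iterations. To our knowledge, the best previous exponent of $n$ in bounds of this type was $2.5$. The method also removes the factor $\sqrt n$ from the known bound in terms of straight line complexity.

Finally, a family of network problems shows that the latter result is optimal for path-following schemes up to a factor $\ln n$, and that the exponent $2$ cannot be pushed below $3/2$.
\end{abstract}

\section{Introduction}

{\bf Motivation.} We study the primal-dual pair of problems
\begin{equation}\label{LP}
\min_{x\ge0}\{\la c,x\ra:\ Ax=b\}\;=\;\max_{y,\ s\ge0}\{\la b,y\ra:\ s+A^Ty=c\},
\end{equation}
where $A\in\R^{m\times n}$ has rank $m$ and $1\le m<n$. Our only assumption is that a strictly feasible pair $u_0=(x_0,s_0)$ is known. Parabolic target-following methods \cite{PTS,AFF} lead from any such pair to a solution without a separate centering phase.

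In \cite{Nes}, Nesterov introduced two schemes of this kind: the auto-correcting method ACPTFM and the second-order method PTFM2. Both have complexity $O(\sqrt n\ln\frac1\epsilon)$. The main result of \cite{Nes} is that they converge quadratically and cubically, respectively, if the solution is unique and non-degenerate and the starting point is close to it. The finite termination tests of \cite{Nes} also need uniqueness, and the extension of the quadratic rate to complementarity problems \cite{LCP} keeps a non-degeneracy assumption. This leaves two questions. Are these assumptions needed? And how many iterations can be slow?

For methods tracing the classical central path, the answer to the first question is known to be negative \cite{YGTZ,Meh,SWM}. The second one is harder. Its natural parameters are the {\em circuit imbalance} and its scaling-invariant version \cite{DHNV,ENV}:
\[
\kappa=\kappa(A)=\max_{B}\|A_B^{-1}A\|_\infty\ \ge 1,\qquad \kappa_*=\inf_D\kappa(AD).
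\]
Here $B$ runs over the bases, $D$ runs over the positive diagonal matrices, and $\|\cdot\|_\infty$ is the largest absolute value of an entry. These numbers do not depend on $b$ and $c$.

Vavasis and Ye \cite{VY} solved (\ref{LP}) exactly in $O(n^{3.5}\ln(n\kappa))$ iterations. Lan, Monteiro and Tsuchiya \cite{LMT} replaced $\kappa$ by $\kappa_*$ using trust-region steps. Dadush, Huiberts, Natura and V\'egh \cite{DHNV} reached $O(n^{2.5}\ln n\,\ln(n\kappa_*))$. For the ordinary Mizuno--Todd--Ye method, Monteiro and Tsuchiya \cite{MT} proved the bound $O(n^{3.5}\ln(n\kappa_*)+n^2\ln\ln\frac1\epsilon)$. The method of Allamigeon, Dadush, Loho, Natura and V\'egh \cite{ADLNV} needs
\begin{equation}\label{old}
O\Big(\sqrt n\,\ln\frac n\eta\,\sum_{i=1}^n\SLC_\eta(\hat x_i)\Big),\qquad \eta\in(0,1],
\end{equation}
iterations, where $\SLC_\eta(\hat x_i)$ is the {\em straight line complexity} of the $i$th variable (see Section~\ref{sc-Var}). In terms of $\kappa_*$, this again gives the exponent $2.5$. More recently, Dadush, Ma, Natura and V\'egh \cite{DMNV} showed that the trust-region method is optimal, within a constant factor, among polygonal lines in the Euclidean neighborhood of the central path. All these methods start from a well-centered point.

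To state our results, denote
\[
\sigma_0=\min_{1\le i\le n} x_0^{(i)}s_0^{(i)},\qquad f_0=\la s_0,x_0\ra+\sigma_0,\qquad \Gamma_0=\frac{f_0}{(n+1)\sigma_0}\ \ge 1 .
\]
On the central path, $\Gamma_0=1$.
\begin{itemize}
\item The unchanged methods ACPTFM and PTFM2 keep their quadratic and cubic rates on every problem (\ref{LP}) (Theorem~\ref{th-Loc}). They reach the duality gap $\epsilon\le f_0/3$ within
\begin{equation}\label{main1}
O\Big(\sqrt n\ln\Gamma_0+m(n-m)\Big[\ln(n\kappa_*)+\ln\ln\frac{f_0}\epsilon\Big]\Big)
\end{equation}
predictor steps (Theorem~\ref{th-Glob}).
\item A new greedy method, with $O(m^2n)$ operations per iteration and the usual bound $O(\sqrt n\ln\frac1\epsilon)$, finds an exact strictly complementary solution within
\begin{equation}\label{main2}
O\Big(\sqrt n\ln\Gamma_0+\min\Big\{m(n-m)\ln(n\kappa_*),\ \ \ln\frac n\eta\,\sum_{i=1}^n\SLC_\eta(\hat x_i)\Big\}\Big)
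\end{equation}
iterations, for every $\eta\in(0,1]$ (Theorem~\ref{th-Main}).
\item On some problems with $\kappa=1$, path-following needs $\Omega(n^{3/2})$ steps. For them, (\ref{main2}) is sharp up to a factor $\ln n$ (Theorem~\ref{th-Low}).
\end{itemize}

The gain of $\sqrt n$ has the following source. Select one variable from each pair $(x^{(i)},s^{(i)})$. For {\em every} selection, the product of the selected variables is monotone along the central path, and it drops by a constant factor whenever they change noticeably (Lemma~\ref{lm-Id}). So we can charge each step to this product, instead of paying $\sqrt n$ steps for each halving of the gap on the curved parts of the path.

We do not close the gap between the exponents $3/2$ and $2$, and we do not remove the term with $\Gamma_0$. Our results concern the number of iterations in exact real arithmetic. We claim no improvement over the running times obtained with fast linear algebra, as in \cite{DMNV}. The absolute constants are not optimized, and we report no experiments.

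\medskip\noindent
{\bf Contents.} Section~\ref{sc-PC} recalls the methods of \cite{Nes}. In Section~\ref{sc-Dir}, we define a one-parameter family of search directions and estimate their size. Section~\ref{sc-Var} contains the main tool, a bound on the total variation of the central path. In Section~\ref{sc-Old}, we apply it to ACPTFM and PTFM2. The new method is analyzed in Section~\ref{sc-New}, and the lower bound is proved in Section~\ref{sc-Low}.

\medskip\noindent
{\bf Notations.} The components of $x\in\R^n$ are $x^{(i)}$, and $X=\operatorname{Diag}(x)$. The vector of ones is $e$. Products, quotients, functions and inequalities are applied to vectors entry by entry. The norm $\|\cdot\|$ is Euclidean. For $B\subseteq\{1,\dots,n\}$, its complement is always denoted by $N$.

\section{Predictor-corrector schemes}\label{sc-PC}

We eliminate $y$ and work with pairs $u=(x,s)$ in the affine set
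\[
\cL=\{(x,s):\ Ax=b,\ s\in c+\im A^T\}.
\]
On $\cL$, the product $\la s,x\ra$ equals the duality gap, so it is an affine function. The direction space $\cL_0=\ker A\times\im A^T$ has dimension $n$, and $\la\Delta^s,\Delta^x\ra=0$ for $\Delta\in\cL_0$.

A control variable is a pair $w=(f,v)\in\R\times\R^n$ with $f>\|v\|^2$. We attach to it the following objects:
\[
\rho=\frac{f-\|v\|^2}{n+1},\quad \mu=\frac f{n+1},\quad \omega=v^2+\rho e,\quad g=\mu e-\omega,\quad \nu=\frac{\|v\|^2}\mu,\quad \mu^*=\frac{f^2}{f-\|v\|^2}\ge f .
\]
The target defined by $w$ is the feasible point with $xs=\omega$. Since $g=\frac{\|v\|^2}{n+1}e-v^2$, direct calculation gives, for $t\in(0,1]$,
\begin{equation}\label{rel}
\begin{gathered}
\omega(tw)=t[\omega+(1-t)g],\qquad \rho(tw)\ge t\rho,\\
\la e,\omega\ra=f-\rho,\qquad \|g\|\le\nu\mu,\qquad (1-\nu)\mu\le\rho\le\mu .
\end{gathered}
\end{equation}
All methods below start from $w_0=(f_0,\sqrt{x_0s_0-\sigma_0e})$. Then $x_0s_0=\omega(w_0)$ and $\mu^*(w_0)=\Gamma_0f_0$. They use the {\em greedy} update $w_{k+1}=t_kw_k$, and we always write $\alpha=1-t$. In particular,
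\begin{equation}\label{nu}
\nu_k\le(n+1)f_k/f_0 .
\end{equation}

For a strictly feasible $u$ and $d\in\R^n$, let $\Delta_1(d)\in\cL_0$ be the solution of $x\Delta^s+s\Delta^x=d$. This is the universal tangent direction of \cite{AFF}. Define
\[
\tilde\Delta=\Delta_1(g-xs),\qquad \hat d=-g-\tilde\Delta^x\tilde\Delta^s,\qquad \hat\Delta=\Delta_1(\hat d).
\]
The predictor step of ACPTFM moves to $u+\alpha\tilde\Delta$, and that of PTFM2 moves to $u+\alpha\tilde\Delta+\alpha^2\hat\Delta$. Both methods have a parameter $r\in(0,1)$. The step size $\alpha\in(0,1)$ is chosen so that the functional proximity measure
\[
\Psi(u,w)=-\ln\frac{f-\la s,x\ra}\rho-\sum_{i=1}^n\ln\frac{x^{(i)}s^{(i)}-(v^{(i)})^2}\rho
\]
takes the value $-r-\ln(1-r)$ at the new pair. As in the analysis of \cite{Nes}, we assume that this equation is solved exactly. If it has no root, then $\alpha=1$ gives an optimal solution. Corrector steps do not change $w$, and the number of consecutive corrector steps is bounded in terms of $r$ \cite{AFF}. For this reason, our index $k$ counts only predictor steps.

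We use three facts from \cite[Sections 5 and 6]{Nes}. First, at the beginning of a predictor step,
\begin{equation}\label{F1}
\|xs-\omega\|\le\tfrac r2\rho,\qquad \la s,x\ra<f .
\end{equation}
Second, the step size satisfies
\begin{equation}\label{F2}
\tfrac r2(1-\alpha)\rho\ \le\
\begin{cases}
\alpha^2\big(\|v\|^2+\|\tilde\Delta^x\tilde\Delta^s\|\big)&\text{for ACPTFM},\\[1mm]
\alpha^3\|\hat\Delta^x\tilde\Delta^s+\hat\Delta^s\tilde\Delta^x\|+\alpha^4\|\hat\Delta^x\hat\Delta^s\|&\text{for PTFM2}.
\end{cases}
\end{equation}
Third, with a constant $\gamma_0>0$ depending only on $r$,
\begin{equation}\label{F3}
\mu^*(w_{k+1})\le\big(1+\gamma_0/\sqrt n\big)^{-1}\mu^*(w_k).
\end{equation}
By (\ref{nu}), any greedy method satisfying (\ref{F3}) ensures, for each fixed $\bar\nu>0$,
\begin{equation}\label{k0}
\nu_k\le\bar\nu\qquad\text{for all } k\ge k_0=O\big(\sqrt n\ln(n\Gamma_0)\big).
\end{equation}

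\section{Local size of the polarized tangent direction}\label{sc-Dir}

Given a set $B$, we regroup the variables into two vectors of $\R^n$:
\[
p=(x_B,s_N),\qquad q=(s_B,x_N).
\]
Directions are regrouped in the same way. Then $pq=xs$, and $\la\Delta^p,\Delta^q\ra=0$ on $\cL_0$. On a straight piece of the central path, for a suitable $B$, the vector $p$ is constant and $q$ is proportional to the gap. Following \cite{ADLNV}, we call such behavior polarized.

Fix a strictly feasible $u$ and a control $w$. Put $h=\sqrt{xs}$, $|z|_p=\|hz/p\|$ and $|z|_q=\|hz/q\|$. For $t>0$, the {\em polarized tangent direction} $\Delta_t(d)\in\cL_0$ is defined by
\begin{equation}\label{sys}
p\,\Delta^q+t\,q\,\Delta^p=d .
\end{equation}
After division by $h$, the two terms on the left are orthogonal. Hence
\begin{equation}\label{pyth}
|\Delta^q|_q^2+t^2|\Delta^p|_p^2=\|d/h\|^2 ,
\end{equation}
and (\ref{sys}) has a unique solution. For $t=1$, it is the direction of Section~\ref{sc-PC}, whatever $B$ is. Elimination of $\Delta^x$ reduces (\ref{sys}) to an $m\times m$ system with the matrix
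\[
\Sigma_B+t^2\Sigma_N,\qquad \Sigma_B=A_BX_BS_B^{-1}A_B^T,\quad \Sigma_N=A_NX_NS_N^{-1}A_N^T .
\]
Our main local quantity is
\[
\lambda_B(t)=\rho^{-1/2}\,|\Delta_t^p(-xs)|_p,\qquad \lambda_B(0)=\lim_{t\downarrow0}\lambda_B(t)\in[0,+\infty].
\]

\begin{lemma}\label{lm-Spec}
For $t>0$, we have
\begin{align}
\rho\lambda_B^2(t)&=\min_{u'\in\cL}\big\{|p'-p|_p^2+t^{-2}|q'|_q^2\big\},\label{var}\\
\rho\lambda_B^2(0)&=\min_{u'\in\cL}\big\{|p'-p|_p^2:\ q'=0\big\}.\label{var0}
\end{align}
Moreover, $\lambda_B^2(t)=\sum_j\frac{a_j}{t^2+\gamma_j}$ with $a_j,\gamma_j\ge0$, and every positive $\gamma_j$ is a root of $\det(\Sigma_B-\gamma\Sigma_N)$. In particular, $\lambda_B(t)$ is non-increasing and $t\lambda_B(t)$ is non-decreasing.
\end{lemma}
\begin{proof}
Parametrize $\cL_0$ by $\Delta=\Delta_1(hz)$, $z\in\R^n$, and put $Pz=h\Delta^p/p$, $Qz=h\Delta^q/q$. Then $P+Q=I$ and $\la Pz,Qz\ra=0$. So the matrix $U=Q-P$ is orthogonal. In a unitary eigenbasis of $U$, the matrices $P$ and $Q$ are diagonal, with entries $P_j=\frac12(1-U_j)$ and $Q_j=\frac12(1+U_j)$, where $|U_j|=1$. The number $P_j\overline{Q_j}$ is purely imaginary. Let $h_j$ be the coordinates of $h$ in this basis.

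For $d=-xs$, system (\ref{sys}) reads $(Q+tP)z=-h$. Therefore
\[
\rho\lambda_B^2(t)=\sum_j\frac{|P_j|^2|h_j|^2}{|Q_j|^2+t^2|P_j|^2}.
\]
The problems (\ref{var}) and (\ref{var0}) are $\min\{\|Pz\|^2+t^{-2}\|Qz+h\|^2\}$ and $\min\{\|Pz\|^2: Qz=-h\}$. Their data are real, so we may allow complex $z$. Minimizing in each coordinate, we get the above sum and its limit.

Finally, $\gamma_j=|Q_j/P_j|^2$ for $P_j\ne0$. If $\gamma_j>0$, then system (\ref{sys}) is singular at the imaginary value $t=-Q_j/P_j$. Hence so is $\Sigma_B+t^2\Sigma_N=\Sigma_B-\gamma_j\Sigma_N$.
\end{proof}

Problem (\ref{var}) is a penalized form of the trust-region subproblems of \cite{LMT}. Problem (\ref{var0}) is a weighted version of Ye's projection onto a guessed optimal face \cite{Ye}.

We choose the partition by the affine-scaling rule of \cite{LMT,ADLNV}. For $\Delta=\Delta_1(-xs)$, let $B(u)$ be the set of indices where $|\Delta^x/x|\le|\Delta^s/s|$. Then
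\begin{equation}\label{Rdef}
R:=\lambda_{B(u)}(1)=\min_B\lambda_B(1).
\end{equation}
Since $\Delta^x/x+\Delta^s/s=-e$, the inequality $\|\Delta^p/p\|_\infty<\frac12$ forces $B=B(u)$. Thus,
\begin{equation}\label{ident}
xs\ge\tfrac12\rho e\ \text{ and }\ \lambda_B(1)\le\tfrac13\quad\Longrightarrow\quad B=B(u).
\end{equation}

A nonzero vector of a subspace is called {\em elementary} if its support is minimal. We use the following standard facts \cite{Roc,ENV}. Every vector of $\ker A$, or of $\im A^T$, is a sum of at most $n$ elementary vectors of the same subspace, whose nonzero entries have the same signs as the corresponding entries of the sum. Such a decomposition is called {\em conformal}. In an elementary vector of either subspace, the ratio of two nonzero entries is at most $\kappa$ in absolute value.

Let $u^*$ be any strictly complementary solution of (\ref{LP}); one always exists. Let $B_*$ be the support of $x^*$. Put $\pi_*=x^*_{\min}s^*_{\min}$, where the minima are taken over the positive entries and $\min\emptyset=+\infty$.

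\begin{lemma}\label{lm-Lift}
Let $B=B_*$. For any $u'\in\cL$, there is $\Delta\in\cL_0$ such that
\[
\Delta^q=-q',\qquad |\Delta^p|_p\le\frac{\kappa\la s,x\ra^2}{2\pi_*h_{\min}}\,\|q'/q\|_\infty ,
\]
where $h_{\min}=\min_ih^{(i)}$. In particular,
\begin{equation}\label{lam0}
\lambda_{B_*}(1)\le\lambda_{B_*}(0)\le\frac{\kappa\la s,x\ra^2}{2\pi_*h_{\min}\sqrt\rho}.
\end{equation}
\end{lemma}
\begin{proof}
Decompose $x^*-x'$ conformally, and let $\Delta^x$ be the sum of the terms whose support meets $N$. Then $\Delta^x_N=-x'_N$. Each of these terms $z$ has $\|z\|_\infty\le\kappa\|z_N\|_1$, so $\|\Delta^x\|_\infty\le\kappa\|x'_N\|_1$. In the same way, we find $\Delta^s$ with $\Delta^s_B=-s'_B$ and $\|\Delta^s\|_\infty\le\kappa\|s'_B\|_1$. Hence
\[
h_{\min}|\Delta^p|_p\le\|q\Delta^p\|_1\le2\kappa\|s_B\|_1\|x_N\|_1\|q'/q\|_\infty .
\]
If $B$ or $N$ is empty, the right-hand side is zero. Otherwise,
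\[
\la s,x\ra=\la s^*,x\ra+\la s,x^*\ra\ge s^*_{\min}\|x_N\|_1+x^*_{\min}\|s_B\|_1,
\]
so $4\pi_*\|s_B\|_1\|x_N\|_1\le\la s,x\ra^2$. For (\ref{lam0}), take $u'=u$ and use (\ref{var0}).
\end{proof}

\section{Variation of the central path}\label{sc-Var}

Let $\bar u(\mu)$, $\mu>0$, be the feasible point with $\bar x\bar s=\mu e$. For $t\in(0,1)$, put
\[
\xi_B(\mu,t)=\ln\frac{\bar p(t\mu)}{\bar p(\mu)}\in\R^n,\qquad \ell(\mu,t)=\min_B\|\xi_B(\mu,t)\| .
\]
The number $\ell(\mu,t)$ shows how far the piece $[t\mu,\mu]$ of the path is from being polarized.

\begin{lemma}\label{lm-Id}
Let $\phi(\tau)=\exp(\tau)-1-\tau$. For every $B$, the vector $\xi=\xi_B(\mu,t)$ satisfies
\begin{equation}\label{id}
-(1-t)\sum_{i=1}^n\xi^{(i)}=\sum_{i=1}^n\big[\phi(\xi^{(i)})+t\phi(-\xi^{(i)})\big]\ \ge\ \tfrac13\min\{1,\|\xi\|^2\}.
\end{equation}
\end{lemma}
\begin{proof}
We have $\bar q(t\mu)=t\exp(-\xi)\bar q(\mu)$. The increments of $\bar p$ and $\bar q$ are orthogonal. Dividing their scalar product by $-\mu$, we get
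\[
\sum_{i=1}^n\big[\exp(\xi^{(i)})+t\exp(-\xi^{(i)})-1-t\big]=0 .
\]
This is the equality in (\ref{id}). The inequality follows from $\phi(\tau)\ge\frac13\min\{1,\tau^2\}$.
\end{proof}

\begin{definition}
A {\em marking} of index $i$ splits $(0,\infty)$ into finitely many intervals and assigns to each of them one of the functions $\ln\bar x^{(i)}(\mu)$, $\ln\bar s^{(i)}(\mu)$. Its cost is the number of intervals plus the sum of the oscillations of the assigned functions on their intervals. Let $\cV_i$ be the infimum of these costs. The {\em variation} of the central path is $\cV=\sum_{i=1}^n\cV_i$.
\end{definition}

Note that $\cV\ge n$, and that $\cV$ does not change when the columns of $A$ are rescaled together with $c$.

\begin{theorem}\label{th-Bud}
For any family of segments $[t_k\mu_k,\mu_k]\subset(0,\infty)$ with disjoint interiors,
\[
\sum_k\frac{\min\{1,\ell^2(\mu_k,t_k)\}}{1-t_k}\ \le\ 5\,\cV .
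\]
\end{theorem}
\begin{proof}
We may assume that the family is finite. For a segment $I=[t\mu,\mu]$, put
\[
W_i(I)=\min\Big\{\ln\frac{\bar x^{(i)}(\mu)}{\bar x^{(i)}(t\mu)},\ \ln\frac{\bar s^{(i)}(\mu)}{\bar s^{(i)}(t\mu)}\Big\}\le\frac12\ln\frac1t,\qquad W(I)=\sum_{i=1}^nW_i(I).
\]
Lemma~\ref{lm-Id}, applied to the partition attaining these minima, gives
\begin{equation}\label{W}
W(I)\ge\frac{\min\{1,\ell^2(\mu,t)\}}{3(1-t)}\ge0 .
\end{equation}

Fix markings of all indices, with total cost $V$. They have at most $V$ breakpoints. Remove from the family the segments with $t_k<\frac12$ that contain a breakpoint in their interior. Their contribution to our sum is at most $2V$. Complete the remaining family to a finite tiling of one segment, adding only tiles with no breakpoint in their interior.

Fix $i$. A tile with a breakpoint of this index in its interior has $t\ge\frac12$, so $W_i\le1$ for it. Every other tile lies in the closure of one interval of the $i$th marking. The tiles lying in the same interval are consecutive, and on each of them $W_i$ is at most the increment of the assigned function. These increments telescope, so their sum is at most the oscillation.

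Summing over $i$, we get $\sum_IW(I)\le V$ for the whole tiling. By (\ref{W}), the added tiles can be dropped, and the remaining family contributes at most $3V$ to our sum. It remains to let $V\to\cV$.
\end{proof}

The next lemma connects $\ell(\mu,t)$ with quantities visible to a method.

\begin{lemma}\label{lm-Chord}
Let $\|xs/\mu-e\|\le\varepsilon<1$, and let $\xi=\xi_B(\mu,t)$ satisfy $\|\xi\|\le1$. Then
\begin{equation}\label{near}
\max\{\bar x(\mu)/x,\ \bar s(\mu)/s\}\le\tfrac1{1-\varepsilon}e,\qquad
\alpha\lambda_B(t)\le\sqrt{\frac\mu\rho}\;\frac{\sqrt{1+\varepsilon}}{1-\varepsilon}\,\big(\alpha\varepsilon+2\|\xi\|\big).
\end{equation}
The first inequality does not need the assumption on $\xi$.
\end{lemma}
\begin{proof}
Write $\bar u=\bar u(\mu)$ and $\zeta=\bar p/p-e$. The equality $\la\bar p-p,\bar q-q\ra=0$ gives
\[
\frac{\|\zeta\|^2}{1+\|\zeta\|}\le\sum_{i=1}^n\frac{(\zeta^{(i)})^2}{1+\zeta^{(i)}}=\la\zeta,e-xs/\mu\ra\le\varepsilon\|\zeta\| .
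\]
So $\|\zeta\|\le\frac\varepsilon{1-\varepsilon}$. This holds for every $B$, which proves the first inequality.

Now take $u'=\bar u+\frac1\alpha(\bar u(t\mu)-\bar u)\in\cL$. Then
\[
\frac{p'-p}p=\zeta+\frac{\bar p}p\cdot\frac{\exp(\xi)-e}\alpha,\qquad \frac{q'}{tq}=\frac{\bar q}q\cdot\frac{\exp(-\xi)-e}\alpha .
\]
We substitute this point in (\ref{var}) and apply the triangle inequality in $\R^{2n}$. It remains to use $h^2\le(1+\varepsilon)\mu e$ and the bound $(\exp(\tau)-1)^2+(\exp(-\tau)-1)^2\le4\tau^2$ for $|\tau|\le1$.
\end{proof}

Let us estimate $\cV$. Following \cite{ADLNV}, let $\hat x_i(\tau)$ be the maximum of $x^{(i)}$ over the primal feasible points whose objective value is within $\tau$ of the optimum. This function is concave and non-decreasing, and $\hat x_i(\tau)/\tau$ is non-increasing. Let $u$ be feasible with $\la s,x\ra\le\tau$. Then $\la s,x'\ra\le2\tau$ for the point $x'$ attaining the maximum. Hence
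\begin{equation}\label{maxp}
x^{(i)}\le\hat x_i(\tau),\qquad s^{(i)}\hat x_i(\tau)\le2\tau .
\end{equation}
In particular, as observed in \cite{ADLNV},
\begin{equation}\label{maxc}
\tfrac1{2n}\hat x_i(n\mu)\le\bar x^{(i)}(\mu)\le\hat x_i(n\mu).
\end{equation}
The number $\SLC_\eta(\hat x_i)$ is the least number of pieces of a continuous piecewise linear function lying between $\eta\hat x_i$ and $\hat x_i$ (we use the convention of \cite{DKNOV2}).

\begin{theorem}\label{th-V}
For every $\eta\in(0,1]$, we have
\begin{align}
\cV&\le2\Big(1+\ln\frac{4n}\eta\Big)\sum_{i=1}^n\SLC_\eta(\hat x_i),\label{V1}\\
\cV&\le6\,m(n-m)\big(1+2\ln(2n^2\kappa_*)\big).\label{V2}
\end{align}
\end{theorem}
\begin{proof}
Consider a piece on which $\eta\hat x_i(\tau)\le a_0+a_1\tau\le\hat x_i(\tau)$. If $a_0,a_1\ge0$, we split it at $\tau=a_0/a_1$. On the left part $\hat x_i(\tau)$, and on the right part $\hat x_i(\tau)/\tau$, varies at most by the factor $2/\eta$. If $a_1<0$, then $\hat x_i$ is non-decreasing while its approximation decreases, so $\hat x_i$ varies at most by the factor $1/\eta$. If $a_0<0$, the symmetric argument applies to $\hat x_i(\tau)/\tau$. Since $\bar s^{(i)}=\mu/\bar x^{(i)}$, inequality (\ref{V1}) follows from (\ref{maxc}).

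For (\ref{V2}), we describe $\hat x_i$ by circuits, an idea used in \cite{DKNOV1}. Let $(x^\circ,s^\circ)$ be a basic optimal pair. Its vectors have at most $m$ and $n-m$ positive entries, respectively. For an elementary $z\in\ker A$ with $z^{(i)}=1$, put
\[
a_z=\min\{x^{\circ(j)}:\ z^{(j)}<0\},\qquad c_z=\max\{s^{\circ(j)}:\ z^{(j)}>0\}.
\]
With the convention $\tau/0=+\infty$, define
\[
F_i(\tau)=\max\Big\{x^{\circ(i)},\ \max_z\min\{a_z,\tau/c_z\}\Big\}.
\]

If $0\le\gamma\le\frac1{n\kappa}\min\{a_z,\tau/c_z\}$, then the point $x^\circ+\gamma z$ is feasible and $\la s^\circ,x^\circ+\gamma z\ra\le\tau$. Hence $\hat x_i\ge F_i/(n\kappa)$.

Conversely, let $x$ be feasible with $\la s^\circ,x\ra\le\tau$. Consider a term $\gamma z$, with $\gamma>0$ and $z^{(i)}=1$, in a conformal decomposition of $x-x^\circ$. If $z^{(j)}<0$, then $\gamma|z^{(j)}|\le x^{\circ(j)}$. If $z^{(j)}>0$, then $\gamma z^{(j)}s^{\circ(j)}\le x^{(j)}s^{\circ(j)}\le\tau$. So $\gamma\le\kappa\min\{a_z,\tau/c_z\}$, and therefore $\hat x_i\le2n\kappa F_i$.

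Thus $F_i$ is finite and positive. Since $F_i(\mu)\le F_i(n\mu)\le nF_i(\mu)$, we obtain from (\ref{maxc})
\begin{equation}\label{stair}
F_i(\mu)/M\le\bar x^{(i)}(\mu)\le MF_i(\mu),\qquad M=2n^2\kappa .
\end{equation}

The function $F_i$ is continuous and consists of alternating pieces of two types. On a piece of the first type, $F_i$ equals a positive entry of $x^\circ$. On a piece of the second type, $\mu/F_i$ equals a positive entry of $s^\circ$. Both $F_i$ and $\mu/F_i$ are non-decreasing, so no entry is used twice. Hence there are at most $2\min\{m,n-m\}+1\le6m(n-m)/n$ pieces. By (\ref{stair}), each of them costs at most $1+2\ln M$. Finally, $\kappa$ can be replaced by $\kappa_*$ because $\cV$ is scaling-invariant.
\end{proof}

Let $\cC$ be the set of positive products $x^{\circ(i)}s^{\circ(j)}$. It has at most $m(n-m)$ elements and contains the breakpoints of all functions $F_i$. Far from $\cC$, the quantity $R$ of (\ref{Rdef}) is small.

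\begin{lemma}\label{lm-Far}
Let $\|xs/\mu-e\|\le\frac35$ and $\rho\ge\frac9{10}\mu$. If $H>1$ and $\cC\cap[\mu/H,H\mu]=\emptyset$, then $R\le20M^3/H$.
\end{lemma}
\begin{proof}
On $[\mu/H,H\mu]$, each $F_i$ is either constant or proportional to its argument. Let $B$ collect the indices of the first kind, and let $F=(F_i(\mu))_{i=1}^n$. For $i\in B$ and $j\in N$, we have $\mu F^{(i)}/F^{(j)}\in\cC$. Hence
\begin{equation}\label{sep}
F^{(i)}/F^{(j)}\notin[1/H,H].
\end{equation}
By the first inequality in (\ref{near}) and $xs\le\frac85\mu e$, all entries of $x/\bar x(\mu)$ and $s/\bar s(\mu)$ lie in $[\frac14,4]$. So $x$ is within the factor $4M$ of $F$, and $s$ is within the same factor of $\mu/F$.

The vector $\Delta=\bar x(\mu/H)-x\in\ker A$ satisfies $|\Delta|\le4MF$ and $0\le(x+\Delta)_N\le MF_N/H$. Decompose it conformally. For a term $z$, let $i(z)$ be an index of its support with the smallest entry of $F$. Let $j$ be an index of the support lying on the other side of the partition. By (\ref{sep}),
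\[
|z^{(j)}|\le\kappa|z^{(i(z))}|\le4M\kappa F^{(i(z))}\le4M\kappa F^{(j)}/H .
\]
Let $x'$ be $x$ plus the sum of the terms with $i(z)\in N$. The included terms are small on $B$, and the omitted ones are small on $N$. Thus all entries of $(x'_B-x_B)/x_B$ and $x'_N/x_N$ are at most $20nM^2\kappa/H$ in absolute value.

The same argument in $\im A^T$, with $\mu/F$ in place of $F$ and with $B$ and $N$ exchanged, gives a corresponding point $s'$. Since $h^2\le2\rho e$, formula (\ref{var}) yields $R\le2\sqrt n\cdot20nM^2\kappa/H\le20M^3/H$.
\end{proof}

\section{Auto-correcting and second-order prediction without non-degeneracy}\label{sc-Old}

In this section, $C$ denotes positive constants depending only on $r$. Their values may change from line to line. Consider a predictor step of ACPTFM or PTFM2 with $\nu\le\frac1{10}$. By (\ref{rel}) and (\ref{F1}),
\begin{equation}\label{reg}
\|xs/\mu-e\|\le\tfrac35,\qquad \tfrac9{10}\mu\le\rho\le\mu .
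\end{equation}
Hence (\ref{pyth}) gives
\begin{equation}\label{lin}
\|\Delta^p/p\|+\|\Delta^q/q\|\le C\|d\|/\mu\qquad\text{for }\Delta=\Delta_1(d).
\end{equation}

Take any $B$, and put $\bar R=\lambda_B(1)+\nu$, $\zeta=\tilde\Delta^p/p$ and $\vartheta=e+\tilde\Delta^q/q$. The definitions of $\tilde\Delta$ and $\hat d$ give
\begin{equation}\label{dhat}
\zeta+\vartheta=g/(xs),\qquad \hat d=-xs\,\vartheta\,(e+\zeta).
\end{equation}
Since $\tilde\Delta=\Delta_1(-xs)+\Delta_1(g)$, we obtain from (\ref{lin}) and (\ref{dhat})
\begin{equation}\label{sizes}
\|\zeta\|+\|\vartheta\|\le C\bar R,\qquad \|\hat\Delta^p/p\|+\|\hat\Delta^q/q\|\le C\bar R(1+\bar R).
\end{equation}
Also, $\|\tilde\Delta^q/q\|_\infty\le1+C\bar R$. Therefore, for both methods, (\ref{F2}) implies
\[
1-\alpha\le C\bar R\sum_{j=2}^4\alpha^j(1+\bar R)^{j-1}.
\]
If $\alpha(1+\bar R)\le\frac12$, the left-hand side is at least $\frac12$, and the right-hand side is at most $C\alpha^2(1+\bar R)^2$. If $\bar R\le1$, the right-hand side is at most $C\bar R$. Choosing $B=B(u)$, we arrive at the following statement.

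\begin{lemma}\label{lm-Step}
There is $C_1\ge1$, depending only on $r$, such that every predictor step with $\nu\le\frac1{10}$ satisfies
\[
\alpha(1+R+\nu)\ge1/C_1,\qquad 1-\alpha\le C_1(R+\nu).
\]
\end{lemma}

\begin{theorem}\label{th-Loc}
Put $\Theta_k=(n+1)\big(\frac\kappa{\pi_*}+\frac1{f_0}\big)f_k$. For every problem (\ref{LP}), every strictly feasible $u_0$ and every $k\ge0$, we have
\[
f_{k+1}\le C\,\Theta_kf_k\quad\text{for ACPTFM},\qquad f_{k+1}\le C\,\Theta_k^2f_k\quad\text{for PTFM2}.
\]
\end{theorem}
\begin{proof}
We may assume that $\Theta=\Theta_k\le\frac1{10}$, since $f_{k+1}\le f_k$. By (\ref{nu}), $\nu\le\Theta$. Take $B=B_*$. In view of (\ref{reg}) and $\la s,x\ra<f$, inequality (\ref{lam0}) gives $R\le\lambda_B(1)\le C\Theta$. So the first claim follows from Lemma~\ref{lm-Step}.

For the second claim, apply Lemma~\ref{lm-Lift} to $u'=u+\tilde\Delta$, for which $q'=q\vartheta$. By (\ref{sizes}), we get $\Delta\in\cL_0$ with $\Delta^q=-q\vartheta$ and $\|\Delta^p/p\|\le C\Theta^2$. By (\ref{dhat}),
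\[
\hat\Delta-\Delta=\Delta_1\big(-xs\,\vartheta\zeta-q\Delta^p\big),
\]
and the norm of the argument is at most $C\mu\Theta^2$. Hence (\ref{lin}) gives $\|\hat\Delta^p/p\|\le C\Theta^2$. At the same time, $\|\hat\Delta^q/q\|+\|\tilde\Delta^p/p\|\le C\Theta$ and $\|\tilde\Delta^q/q\|_\infty\le C$. The expressions in (\ref{F2}) do not change when $(x,s)$ is replaced by $(p,q)$. So the right-hand side of (\ref{F2}) is at most $C\mu\Theta^2$, and $1-\alpha\le C\Theta^2$.
\end{proof}

On non-degenerate problems, the coefficients in Theorem~\ref{th-Loc} may be larger than those in \cite{Nes}. Like those, they depend on $b$ and $c$. The next result is free of this dependence.

\begin{theorem}\label{th-Glob}
Let $0<\epsilon\le f_0/3$. Both ACPTFM and PTFM2 ensure $f_k\le\epsilon$ after a number of predictor steps bounded by (\ref{main1}). The hidden constant depends only on $r$.
\end{theorem}
\begin{proof}
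The methods are invariant under column scaling, so we may assume that $\kappa\le2\kappa_*$. Take $k_0$ from (\ref{k0}) with $\bar\nu=\frac1{10}$; this number fits in (\ref{main1}). It remains to count the steps $k\ge k_0$ with $f_{k+1}>\epsilon$.

Let $\cC'$ be the set of logarithms of the elements of $\cC\cup\{\mu_0\}$, and let $D_k$ be the distance from $\ln\mu_k$ to $\cC'$. By (\ref{nu}), $\nu_k\le(n+1)\exp(-D_k)$. Hence Lemmas~\ref{lm-Far} and~\ref{lm-Step} give, whenever $D_k>0$,
\begin{equation}\label{jump}
\ln\mu_k-\ln\mu_{k+1}\ge D_k-L,\qquad L:=\ln\big(C_1(20M^3+n+1)\big)=O(\ln(n\kappa_*)).
\end{equation}
Put $\bar\alpha=1/(14C_1)$. We divide the steps into three groups.

{\em Steps with $\alpha_k\le\bar\alpha$.} Let $\ell=\ell(\mu_k,t_k)$. If $\ell\le1$, then Lemma~\ref{lm-Chord}, (\ref{reg}) and the inequality $R\le\lambda_B(t)$ give $\alpha R\le2\alpha+7\ell$. By Lemma~\ref{lm-Step}, $1/C_1\le4\alpha+7\ell$. So $\ell\ge\bar\alpha$ in all cases. By Theorem~\ref{th-Bud}, there are $O(\cV)$ such steps, and (\ref{V2}) applies.

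{\em Steps with $\alpha_k>\bar\alpha$ and $D_k\le2L$.} Each of them decreases $\ln\mu$ at least by $\bar\alpha$. So their number is at most $|\cC'|(1+4L/\bar\alpha)$.

{\em Steps with $D_k>2L$.} By (\ref{jump}), such a step decreases $\ln\mu$ at least by $D_k/2$. In particular, $2\le D_k\le2\ln\frac{f_0}\epsilon$. The points of $\cC'$ and the midpoints between its neighboring points split the real line into $2|\cC'|$ intervals. Within one interval, the successive values $D_k$ of this group either grow at least by the factor $\frac32$, or decrease at least by the factor $2$. So each interval contains $O(1+\ln\ln\frac{f_0}\epsilon)$ such steps.

Since $|\cC'|\le m(n-m)+1$, the theorem is proved.
\end{proof}

\section{Polarized predictor step and finite termination}\label{sc-New}

We now eliminate $\epsilon$ from the bound. To this end, we let the matrix of the linear system depend on the intended reduction $t$. Denote $\theta=\rho^{-1/2}\|g/h\|$.
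\begin{equation}\label{met}
\fbox{\parbox{0.84\textwidth}{
\begin{center}{\bf Polarized Parabolic Target Following Method}\end{center}
{\bf Initialization.} Take a strictly feasible $u_0$ and define $w_0$ as in Section~\ref{sc-PC}. Set $\delta=\frac1{400}$.

\medskip
{\bf $k$th iteration ($k\ge0$).} All quantities refer to $(u_k,w_k)$.

\medskip
{\bf a)} Compute $\Delta_1(-x_ks_k)$ and set $B=B(u_k)$.

\medskip
{\bf b)} If $\lambda_B(0)\le\frac13$, return the solution of (\ref{var0}) and {\sc Stop}.

\medskip
{\bf c)} Find $t_k\in(0,1)$ such that $\frac\delta8\le(1-t_k)\big(\lambda_B(t_k)+\theta\big)\le\delta$.

\medskip
{\bf d)} Set $w_{k+1}=t_kw_k$ and $u_{k+1}=u_k+\Delta_{t_k}\big(\omega(w_{k+1})-x_ks_k\big)$.
\medskip
}}
\end{equation}
The value $t_k$ exists by continuity, since at Step c) we have $\lambda_B(0)>\delta$. Put $\beta=3\delta^2$. The next lemma shows that no corrector steps are needed.

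\begin{lemma}\label{lm-Inv}
All points $u_k$ are strictly feasible and satisfy
\begin{equation}\label{inv}
\|x_ks_k-\omega(w_k)\|_1\le\beta\rho(w_k),\qquad \la s_k,x_k\ra<f_k .
\end{equation}
Inequality (\ref{F3}) holds with $\gamma_0=\delta/24$. The point returned at Step b) is a strictly complementary solution of (\ref{LP}).
\end{lemma}
\begin{proof}
By (\ref{rel}), the second inequality in (\ref{inv}) follows from the first one. The first one holds for $k=0$. Assume that it holds for the current pair. Then $xs\ge(1-\beta)\omega\ge(1-\beta)\rho e$.

Put $E=\omega-xs+\alpha g$. By (\ref{rel}), the new target is $\omega_+=t(xs+E)$. So the step is $\Delta=\alpha\Delta_t(-xs)+t\Delta_t(E)$. Let $\zeta=\Delta^p/p$. Using (\ref{pyth}), we get
\[
\frac{\|E/h\|}{\sqrt\rho}\le\frac\beta{\sqrt{1-\beta}}+\alpha\theta\le1.01\,\delta,\qquad
\frac{\|h\zeta\|}{\sqrt\rho}\le\alpha\lambda_B(t)+\frac\beta{\sqrt{1-\beta}}+\alpha\theta\le1.01\,\delta .
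\]
In particular, $p_+=p(e+\zeta)\ge\frac12p$. System (\ref{sys}) says that $pq_+=\omega_+-t\,xs\,\zeta$. Multiplying by $e+\zeta$, we obtain
\[
x_+s_+-\omega_+=t\,(\zeta E-xs\,\zeta^2).
\]
The $\ell_1$-norm of this vector is at most $2(1.01\,\delta)^2t\rho\le\beta\rho(tw)$. Consequently, $x_+s_+>0$ and $q_+>0$.

Next, let $\Gamma=\mu/\rho\ge1$. By (\ref{pyth}), $t^2\lambda_B^2(t)\le f/\rho=(n+1)\Gamma$. Also,
\[
(1-\beta)\rho\,\theta^2\le\sum_{i=1}^n\frac{(\mu-\omega^{(i)})^2}{\omega^{(i)}}\le\frac{n\mu^2}\rho-2n\mu+f\le n\Gamma^2\rho .
\]
Hence the rule of Step c) gives $\frac\delta8\le3\sqrt n\,\Gamma\alpha/t$. Since $\mu^*(w)/\mu^*(tw)=1+\Gamma\alpha/t$, we get (\ref{F3}).

Finally, the point returned at Step b) has $q'=0$ and $\|p'/p-e\|\le\frac1{3\sqrt{1-\beta}}<\frac12$.
\end{proof}

Step c) does not require repeated factorizations. A strongly polynomial procedure for the related trust-region subproblem is given in \cite{DMNV}. We need only constant accuracy, so an elementary search is enough.

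\begin{lemma}\label{lm-Cost}
One iteration of method (\ref{met}) can be performed with $O(m^2n)$ arithmetic operations, comparisons and square roots.
\end{lemma}
\begin{proof}
Write $\lambda=\lambda_B$. The spectral formula in the proof of Lemma~\ref{lm-Spec} shows that $\lim_{t\downarrow0}\rho t^2\lambda^2(t)=\min_{u'\in\cL}|q'|_q^2$. This problem and (\ref{var0}) split into primal least-squares problems with $m$ equations and dual ones with $m$ unknowns. They are solved in $O(m^2n)$ operations.

Within the same budget, we compute a Cholesky factor of $\Sigma_B+\Sigma_N$ and a Householder reduction. They give a matrix $G$ and a tridiagonal matrix $T$, $0\preceq T\preceq I$, such that
\[
G(\Sigma_B+t^2\Sigma_N)G^T=I-T+t^2T\qquad\text{for all }t .
\]
After that, each direction $\Delta_t(d)$ costs $O(mn)$. So we can afford $O(m)$ values of $\lambda$.

Let $\bar R=\lambda(1)+\theta$. By Lemma~\ref{lm-Spec}, $\bar R\le\lambda(t)+\theta\le\bar R/t$. If $\bar R\ge\delta/7$, then $t=\bar R/(\bar R+\delta)$ is acceptable. Otherwise, it is enough to find $t\le\frac12$ with $\lambda(t)\in[\frac\delta4,\frac\delta2]$. Note that $\lambda(\frac12)<\frac\delta2<\lambda(0)$.

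The three-term recurrence gives the coefficients of $\det(I-T+\gamma T)$ in $O(m^2)$ operations. This polynomial is a monomial times $\prod_l(\gamma+\gamma'_l)$, where $\gamma'_1\ge\gamma'_2\ge\dots>0$ include all positive $\gamma_j$ of Lemma~\ref{lm-Spec}. So we know the elementary symmetric functions $E_l$ of these numbers, and $1\le E_l/(\gamma_1'\cdots\gamma_l')\le2^m$. Thus $\sqrt{\gamma'_l}$ lies between the two values $2^{\pm m}\sqrt{E_l/E_{l-1}}$.

We evaluate $\lambda$ at the following nodes: $0$, $\frac12$, and all of the above values that are smaller than $\frac12$. If no node is acceptable, there are neighboring nodes $t_-<t_+$ with $\lambda(t_-)>\frac\delta2$ and $\lambda(t_+)<\frac\delta4$.

If $t_+\le4^mt_-$, we halve $t_+$ until $\lambda\ge\frac\delta4$. This takes at most $2m$ trials. The result is acceptable since $\lambda(t/2)\le2\lambda(t)$.

Otherwise, the interval $(t_-^2,t_+^2)$ contains no $\gamma_j$. Let $\varsigma=\lim_{t\downarrow t_-}t\lambda(t)$. Treating separately the terms with $\gamma_j\le t_-^2$ and with $\gamma_j\ge t_+^2$, we get
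\[
\varsigma^2/t^2\le\lambda^2(t)\le2\varsigma^2/t^2+2\lambda^2(t_+),\qquad t_-<t\le t_+ .
\]
Since $\lambda(t_-)>\frac\delta2$, we have $\varsigma>0$ and $\varsigma\ge\frac\delta2t_-$. Also, $\varsigma\le t_+\lambda(t_+)<\frac\delta4t_+$. Hence $t=4\varsigma/\delta$ belongs to $(t_-,t_+)$ and is acceptable.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{th-Main}
For every problem (\ref{LP}) and every strictly feasible $u_0$, method (\ref{met}) has the following properties.
\begin{enumerate}
\item Its iterates satisfy $\la s_k,x_k\ra<f_k\le\Gamma_0f_0\big(1+\frac\delta{24\sqrt n}\big)^{-k}$.
\item If $\mu^*(w_k)\le\frac{\pi_*}{2(n+1)\kappa}$, then it stops at iteration $k$.
\item There are an absolute constant $C_2$ and an index $k_0=O(\sqrt n\ln(n\Gamma_0))$ such that, as long as the method runs,
\begin{equation}\label{super}
\sum_{k=k_0}^{k_0+j-1}\frac1{\alpha_k}\le C_2\cV,\qquad f_{k_0+j}\le f_0\exp\Big(-\frac{j^2}{C_2\cV}\Big).
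\end{equation}
\item It returns a strictly complementary solution after $O(\sqrt n\ln\Gamma_0+\cV)$ iterations. In particular, the bound (\ref{main2}) holds.
\end{enumerate}
\end{theorem}
\begin{proof}
Item 1 follows from Lemma~\ref{lm-Inv}. Under the condition of Item 2, inequality (\ref{lam0}) gives
\[
\lambda_{B_*}(1)\le\lambda_{B_*}(0)\le\frac{\kappa f^2}{2\pi_*\sqrt{1-\beta}\,\rho}=\frac{(n+1)\kappa\mu^*}{2\pi_*\sqrt{1-\beta}}<\frac13 .
\]
By (\ref{ident}), $B(u_k)=B_*$, and the test at Step b) succeeds.

For Item 3, take $k_0$ from (\ref{k0}) with $\bar\nu=\beta$, and consider a step with $k\ge k_0$. By (\ref{rel}) and (\ref{inv}),
\[
\|xs/\mu-e\|\le2\beta,\qquad \rho\ge(1-\beta)\mu,\qquad \theta\le2\beta .
\]
We claim that $\ell=\ell(\mu,t)\ge\delta/80$. Suppose not, and let $B'$ attain the minimum in the definition of $\ell$. By Lemma~\ref{lm-Chord},
\[
\alpha\lambda_{B'}(t)\le2.02\,(\beta+\ell).
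\]
If $t\ge\frac12$, then Lemma~\ref{lm-Spec} and (\ref{Rdef}) give $\lambda_B(t)\le2\lambda_B(1)\le2\lambda_{B'}(1)\le2\lambda_{B'}(t)$. If $t<\frac12$, then $\lambda_{B'}(1)\le\lambda_{B'}(t)\le4.04\,(\beta+\ell)<\frac13$, so $B=B'$ by (\ref{ident}). In both cases,
\[
\alpha\big(\lambda_B(t)+\theta\big)\le4.04\,(\beta+\ell)+2\beta\le7\beta+5\ell<\frac\delta{16}+\frac\delta{16}.
\]
This contradicts the rule of Step c), and the claim is proved.

The segments $[t_k\mu_k,\mu_k]=[\mu_{k+1},\mu_k]$ have disjoint interiors. So Theorem~\ref{th-Bud} gives the first inequality in (\ref{super}), with $C_2=5(80/\delta)^2$. The second one follows from
\[
j^2\le\Big(\sum_k\frac1{\alpha_k}\Big)\Big(\sum_k\alpha_k\Big)\le C_2\cV\ln\frac{f_{k_0}}{f_{k_0+j}} .
\]

Since $\alpha_k<1$, the method makes at most $k_0+C_2\cV$ steps before it stops. As $\sqrt n\ln n\le n\le\cV$, Item 4 follows from Lemma~\ref{lm-Inv} and Theorem~\ref{th-V}.
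\end{proof}

The method does not use the values of $\kappa_*$, $\pi_*$ or $\cV$.

\section{Lower complexity bound}\label{sc-Low}

Let $\eta\in(0,1)$. We call a sequence of feasible points {\em $\eta$-regular} if, for any two consecutive points $u$ and $u_+$, the point $u$ is strictly feasible and
\begin{equation}\label{regu}
xs\ge\eta\la s,x\ra e,\qquad \max\{x_+/x,\ s_+/s\}\ge\eta e .
\end{equation}
By the proof of Lemma~\ref{lm-Inv}, method (\ref{met}) started on the central path generates such a sequence with $\eta=\frac1{2n}$.

The vertices of any polygonal line in the wide neighborhood $\{xs\ge4\eta\la s,x\ra e\}$, up to the first optimal one, also form an $\eta$-regular sequence. This is the polarization property of \cite{ADLNV}. Indeed, suppose that both ratios in (\ref{regu}) are at most $\tau\in(0,\eta)$ for some index $i$. At the point $\tau u+(1-\tau)u_+$, the $i$th product is then at most $4\tau^2\la s,x\ra$, while the gap is at least $\tau\la s,x\ra$. So this point is outside the neighborhood.

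Our example uses data of widely different magnitudes, as in the tropical constructions of \cite{ABGJ}. Here they appear only in $b$ and $c$.

\begin{theorem}\label{th-Low}
Let $J\ge2$ be an integer, $n=5J^2$, and $\eta\in(0,1)$. Put $T=17J^2/\eta^4$. There is a strictly feasible problem (\ref{LP}) with $n$ variables, $\kappa=1$ and $\cV=O(n^{3/2}\ln n)$, for which every $\eta$-regular sequence reducing the gap from at least $T^{8J^3}$ to at most $1/T$ has at least $(n/5)^{3/2}$ steps.
\end{theorem}
\begin{proof}
Let $L=J^2$, and let the indices $i,j,l$ run over $\{0,\dots,J-1\}$. Consider the following problem in the non-negative variables $y_{il}$, $y'_{jl}$, $z_{ij}$:
\[
\begin{gathered}
\min\ \sum_{i,l}T^{4Ll-2L}\,y_{il}+\sum_{j,l}T^{4Ll+j}\,y'_{jl}\\
\text{s.t.}\quad\sum_jz_{ij}=\sum_ly_{il},\quad \sum_iz_{ij}=\sum_ly'_{jl},\quad y_{il}\le T^{4Ll+Ji},\quad y'_{jl}\le T^{4Ll+2L}.
\end{gathered}
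\]
With slacks for the upper bounds, it has $5J^2$ variables. It is a circulation problem, so its matrix is totally unimodular and $\kappa=1$. A small constant flow is strictly feasible. The primal feasible set is bounded, so the dual problem is strictly feasible too. The optimal value is zero.

Define
\[
\begin{aligned}
\varphi_i(\gamma)&=\max_l\min\{4Ll+Ji,\ \gamma-4Ll+2L\},\\
\varphi'_j(\gamma)&=\max_l\min\{4Ll+2L,\ \gamma-4Ll-j\}.
\end{aligned}
\]
Let $\hat z_{ij}$ be the function $\hat x$ of Section~\ref{sc-Var} for the variable $z_{ij}$. Then
\begin{equation}\label{trop}
\tfrac12\le\hat z_{ij}(T^\gamma)\big/T^{\min\{\varphi_i(\gamma),\varphi_j'(\gamma)\}}\le J .
\end{equation}
The upper bound follows from the two balance equations. For the lower bound, we send flow through $z_{ij}$, one variable $y_{il}$ and one variable $y'_{jl'}$.

For $|\gamma-8Ll|\le L$, both maxima are attained at the index $l$. On this segment, $\varphi_i(\gamma)=4Ll+Ji$ and $\varphi'_j(\gamma)=\gamma-4Ll-j$. Thus the slope of their minimum changes from one to zero at
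\[
\gamma_{ijl}=8Ll+Ji+j .
\]
These are $J^3$ distinct integers in $[0,8J^3)$. Fix one of them, and put $\tau_\pm=T^{\gamma_{ijl}\pm1/2}$.

Suppose that one step goes from a gap $\tau\ge\tau_+$ to a gap at most $\tau_-$. Let $(x,s)$ and $(x_+,s_+)$ now denote the entries corresponding to $z_{ij}$, and write $\hat z=\hat z_{ij}$. By (\ref{maxp}), (\ref{regu}) and monotonicity,
\[
x\ge\tfrac\eta2\hat z(\tau)\ge\tfrac\eta2\hat z(\tau_+),\qquad s\ge\frac{\eta\tau}{\hat z(\tau)}\ge\frac{\eta\tau_+}{\hat z(\tau_+)},\qquad x_+\le\hat z(\tau_-),\qquad s_+\le\frac{2\tau_-}{\hat z(\tau_-)} .
\]
By (\ref{trop}), both $x_+/x$ and $s_+/s$ are at most $4J/(\eta\sqrt T)<\eta$. This contradicts (\ref{regu}). Hence the gaps of the sequence visit each of the $J^3$ disjoint intervals $(\tau_-,\tau_+)$.

It remains to bound $\cV$. Note that $\max_j\varphi_j'=\varphi_0'$ and $\max_i\varphi_i=\varphi_{J-1}$. As in (\ref{trop}), the function $\hat x$ of $y_{il}$ at $T^\gamma$ is within the factor $J^2$ of the minimum of three quantities: its capacity, $T^\gamma$ divided by its cost, and $T^{\varphi'_0(\gamma)}$. The same holds for $y'_{jl}$ with $\varphi_{J-1}$. For the slacks, $\hat x$ is constant. So, for every variable, $\hat x$ is within the factor $J^2$ of a function with $O(J)$ pieces, each of them constant or proportional to the argument. By (\ref{V1}), with $J^{-4}$ in the role of $\eta$, we get $\cV=O(J^3\ln J)$.
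\end{proof}

On these problems, taken with $\eta=\frac1{2n}$ and started on the central path at a large gap, method (\ref{met}) makes between $\Omega(n^{3/2})$ and $O(n^{3/2}\ln n)$ iterations. Thus, for regular sequences, the bounds in terms of $\cV$ and of straight line complexity cannot be improved in general by more than a factor $\ln n$. The exact exponent of $n$ in the bound through $\kappa_*$ lies in $[\frac32,2]$ and remains open.

\begin{thebibliography}{99}
\small

\bibitem{ABGJ} X.~Allamigeon, P.~Benchimol, S.~Gaubert, M.~Joswig. Log-barrier interior point methods are not strongly polynomial. {\em SIAM J. Appl. Algebra Geom.} 2 (2018).

\bibitem{ADLNV} X.~Allamigeon, D.~Dadush, G.~Loho, B.~Natura, L.~A.~V\'egh. Interior point methods are not worse than Simplex. {\em SIAM J. Comput.} (2025). arXiv:2206.08810.

\bibitem{DHNV} D.~Dadush, S.~Huiberts, B.~Natura, L.~A.~V\'egh. A scaling-invariant algorithm for linear programming whose running time depends only on the constraint matrix. {\em Proc. STOC} (2020).

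\bibitem{DKNOV1} D.~Dadush, Z.~K.~Koh, B.~Natura, N.~Olver, L.~A.~V\'egh. A strongly polynomial algorithm for linear programs with at most two nonzero entries per row or column. {\em Proc. STOC} (2024).

\bibitem{DKNOV2} D.~Dadush, Z.~K.~Koh, B.~Natura, N.~Olver, L.~A.~V\'egh. Solving classes of linear programs with strongly polynomial straight line complexity in strongly polynomial time. arXiv:2610.26073 (2026).

\bibitem{DMNV} D.~Dadush, H.~Ma, B.~Natura, L.~A.~V\'egh. Trust region interior point methods: optimal $\ell_2$- and faster wide-neighborhood path following (2026).

\bibitem{ENV} F.~Ekbatani, B.~Natura, L.~A.~V\'egh. Circuit imbalance measures and linear programming. arXiv:2108.03616 (2021).

\bibitem{AFF} M.~E.-Nagy, T.~Ill\'es, Yu.~Nesterov, P.~R.~Rig\'o. New interior-point algorithm for linear optimization based on a universal tangent direction. Preprint (2024).

\bibitem{LCP} M.~E.-Nagy, T.~Ill\'es, Yu.~Nesterov, P.~R.~Rig\'o. Interior-point algorithms for monotone linear complementarity problem based on different predictor directions. arXiv:2507.22185 (2025).

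\bibitem{LMT} G.~Lan, R.~D.~C.~Monteiro, T.~Tsuchiya. A polynomial predictor-corrector trust-region algorithm for linear programming. {\em SIAM J. Optim.} 19 (2009).

\bibitem{Meh} S.~Mehrotra. Quadratic convergence in a primal-dual method. {\em Math. Oper. Res.} 18 (1993).

\bibitem{MT} R.~D.~C.~Monteiro, T.~Tsuchiya. A new iteration-complexity bound for the MTY predictor-corrector algorithm. {\em SIAM J. Optim.} 15 (2005).

\bibitem{PTS} Yu.~Nesterov. Parabolic target space and primal-dual interior-point methods. {\em Discrete Appl. Math.} 156 (2008).

\bibitem{Nes} Yu.~Nesterov. Local and global convergence of greedy parabolic target-following methods for linear programming. arXiv:2412.14934 (2024).

\bibitem{Roc} R.~T.~Rockafellar. The elementary vectors of a subspace of $R^N$. In {\em Combinatorial Mathematics and Its Applications}, Univ. of North Carolina Press (1969).

\bibitem{SWM} J.~Stoer, M.~Wechs, S.~Mizuno. High order infeasible-interior-point methods for solving sufficient linear complementarity problems. {\em Math. Oper. Res.} 23 (1998).

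\bibitem{VY} S.~A.~Vavasis, Y.~Ye. A primal-dual interior point method whose running time depends only on the constraint matrix. {\em Math. Program.} 74 (1996).

\bibitem{Ye} Y.~Ye. On the finite convergence of interior-point algorithms for linear programming. {\em Math. Program.} 57 (1992).

\bibitem{YGTZ} Y.~Ye, O.~G\"uler, R.~A.~Tapia, Y.~Zhang. A quadratically convergent $O(\sqrt nL)$-iteration algorithm for linear programming. {\em Math. Program.} 59 (1993).

\end{thebibliography}

\end{document}
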